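\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\CU{{\mathcal U}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\fd{{\mathfrak d}}
\def\hR{{\widehat R}}

\begin{document}

\title{Simplicity of the Zeros of Wronskians of Hermite Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All nonzero zeros of every Wronskian of Hermite polynomials are shown to be simple, as conjectured by Veselov. The proof is a $2$-adic induction on the $2$-quotient of the associated partition. Applications include the exact number of real zeros of these Wronskians and the form of the poles of monodromy-free potentials of quadratic growth.
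\end{abstract}

\maketitle

\section{Introduction}

Let $H_n$ be the Hermite polynomial of degree $n$. For a set $I=\{n_1<\dots<n_m\}$ of nonnegative integers, consider the Wronskian
$$
W_I(x):=\det\big[H_{n_j}^{(i-1)}(x)\big]_{i,j=1}^m .
$$
Up to a constant, it is the value at $t_1=\dots=t_m=x$ of the symmetrized Slater determinant $\det[H_{n_j}(t_i)]/\prod_{i<j}(t_j-t_i)$ of $m$ fermions in a harmonic potential.

When the degrees are consecutive, such determinants are well understood for every positive measure. Karlin and Szeg\H{o} \cite{KS} counted their real zeros, and Dimitrov and Xu \cite{DX} expressed them as Hankel determinants and as Selberg type integrals. For arbitrary $I$, the polynomials $W_I$ describe the monodromy-free potentials of quadratic growth \cite{Ob}, and they govern the zeros of exceptional Hermite polynomials \cite{KM} and the asymptotics of monster potentials \cite{CM}. In the 1990s Veselov conjectured that all zeros of $W_I$ other than $x=0$ are simple; see \cite{FHV}.

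The conjecture has been proved for several special families. These are consecutive degrees \cite{Du}, the Okamoto polynomials \cite{FOU}, Wronskians of two polynomials (see \cite{GG,Gr}), the partitions $(n,k,k-1,\dots,1)$ and some others \cite{Gr}, and certain arithmetic progressions of difference four \cite{WZ}. In this paper we prove it for every $I$.

The corresponding statement for Laguerre polynomials fails for some parameters, and our proof is arithmetic. It uses the prime $2$ only. Newton polygons were applied to $W_I$ by Grosu and Grosu \cite{Gr}, following Schur. Bonneux, Dunning and Stevens \cite{BDS} described $W_I$ by the $2$-core and the $2$-quotient of a partition, and proposed these as tools for the conjecture. We combine the $2$-quotient with the Artin--Hasse exponential, used as in Dwork's splitting functions \cite{Dw}. The quantity carried through the induction is the quadratic defect \cite[\S63]{OM} of a zero. We also use the equations for the poles of rational solutions of integrable equations, which go back to \cite{AMM,Kr}.

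Section 2 states the results and Section 3 proves the main theorem. The corollaries are derived in Section 4, and Section 5 contains examples.

\section{Main results on Wronskians of Hermite polynomials}

\begin{thm}\label{thm:main}
For every finite set $I$ of nonnegative integers, all zeros of $W_I$ in $\CC\setminus\{0\}$ are simple.
\end{thm}

\begin{cor}\label{cor:coprime}
Let $j,k\notin I$ be distinct. No two of $W_I$, $W_{I\cup\{j\}}$, $W_{I\cup\{k\}}$ have a common zero other than $0$.
\end{cor}

\begin{cor}\label{cor:sparse}
A nontrivial linear combination of $m$ Hermite polynomials has no zero of multiplicity greater than $m$ in $\CC\setminus\{0\}$.
\end{cor}

Let $\lambda=(n_m-m+1,\dots,n_2-1,n_1)$ be the partition associated with $I$. The next formula was obtained in \cite{GG} under a nondegeneracy hypothesis that was left open for Hermite polynomials.

\begin{cor}\label{cor:real}
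Let $d$ be the number of odd elements of $I$ minus the number of even ones, and let $e\in\{0,1\}$ be the parity of $m$. Then $W_I$ has exactly
$$
\lambda_1-\lambda_2+\lambda_3-\cdots-\tfrac12|d+e|
$$
nonzero real zeros.
\end{cor}

\begin{cor}\label{cor:potential}
Let $V(x)=x^2+O(1)$, $x\to\infty$, be a rational function such that all solutions of $-y''+Vy=Ey$ are meromorphic in $\CC$ for every $E$. Then the principal part of $V$ at every pole $x_0\ne0$ is $2/(x-x_0)^2$.
\end{cor}

Theorem \ref{thm:main} follows from a quantitative statement about a larger family of polynomials, which the induction requires. Let $\CC_2$ be the completed algebraic closure of $\QQ_2$. For a sequence $p=(p_1,p_2,p_4,p_8,\dots)$, let $s_{\lambda/\mu}(p)$ be the skew Schur function evaluated at these power sums, all other power sums being zero. We call $\omega=(\omega_2,\omega_3,\dots)$ \emph{admissible} if $\omega_j\in2^{2^{j-1}-1}\ZZ_2$ for all $j$. Throughout, $u=2t$ and
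$$
\xi_\mu(t):=s_{\lambda/\mu}(1,u,\omega_2u^2,\omega_3u^4,\dots),\qquad \tau:=\xi_0,\qquad \|\xi(t)\|:=\max_\mu|\xi_\mu(t)|,
$$
where $0$ denotes the empty partition and $|\cdot|$ is the $2$-adic absolute value.

\begin{thm}\label{thm:2adic}
Let $\omega$ be admissible, and let $t\in\CC_2$ be a zero of $\tau$ with $|2t|\le1$. Then $|\tau'(t)|>|2|^{2/3}\|\xi(t)\|$. If $\omega=0$, then all zeros of $\tau$ satisfy $|2t|\le1$.
\end{thm}

Indeed, $W_I(x/\sqrt2)$ is a nonzero multiple of $s_\lambda(x,-1,0,\dots)=x^{|\lambda|}\tau(-1/(2x^2))$ with $\omega=0$, by the Jacobi--Trudi formula. This $\tau$ has rational coefficients, so Theorem \ref{thm:2adic} implies Theorem \ref{thm:main}.

\section{Proof of the main result}

We first describe the plan. The polynomial $\tau$ is expressed through two polynomials $\tau^A$, $\tau^B$ of smaller partitions, evaluated at points that depend quadratically on $t$. At a zero of $\tau$, the derivative can be small only if these points are close to zeros of $\tau^A$ and $\tau^B$. The derivative is then, roughly, an element of a field $F$ containing the zero of $\tau^A$, plus a multiple of a square root of that zero. The two cannot cancel if the zero is far enough from the squares of $F$. Most of the work goes into showing that this last property is inherited by the zeros of $\tau$.

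\smallskip\noindent\emph{Notation.} Let $\pi=1+i$, and normalize the valuation by $v(\pi)=1$, $v(2)=2$. For rational $c$, $\pi^c$ stands for any element of valuation $c$. We write $x=O(y_1,\dots,y_k)$ if $|x|\le\max|y_j|$, $x=o(y)$ if $|x|<|y|$, and $x\asymp y$ if $|x|=|y|$. \emph{There are no implied constants.} For functions on a closed disc these symbols refer to the supremum norm, and we use Cauchy's inequalities without comment. Let $K$ be the completed maximal unramified extension of $\QQ_2(i)$, and put
$$
f_*:=(1+i)/2,\qquad \CU:=\{t: v(u-i)\ge3/2\}.
$$

\subsection{Lemmas on Schur functions}

We refer to \cite[Chapter I]{Mac} for symmetric functions. Let $n=|\lambda|$, $\partial_k=k\,\partial/\partial p_k$ and $\CD=\sum_{k\ge4}p_k\partial_k$. Then $\partial_k\xi_\mu$ is an integer combination of the $\xi_{\mu'}$ with $|\mu'|=|\mu|+k$. In particular, $\partial_1$ adds a box to $\mu$ in all possible ways, and $\partial_2\tau=\xi_2-\xi_{11}$. Homogeneity and the Pl\"ucker relation give
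\begin{gather}
u\xi_\mu'=(u\partial_2+\CD)\xi_\mu=(n-|\mu|)\xi_\mu-\partial_1\xi_\mu,\label{eq:euler}\\
\tau\xi_{22}-\xi_1\xi_{21}+\xi_2\xi_{11}=0.\label{eq:plucker}
\end{gather}
Let $|u|=1$, and scale $\xi$ by a constant so that $\|\xi\|=1$ at the point considered. These identities and $2\xi_2=\partial_1^2\tau+\partial_2\tau$ yield
\begin{gather}
\partial_2\tau,\ \ \xi_1',\ \ \xi_2^2,\ \ \xi_{11}^2=O(\tau,\xi_1,2),\label{eq:small}\\
\tfrac12u^2\tau''=\xi_2+\tfrac12(u-1)\tau'+O(\tau,\tau',\partial_4\tau,4).\label{eq:link}
\end{gather}

Let $E=(1,1,1,\dots)$. The generating function of the $h_k(E)$ is the Artin--Hasse exponential, so all $s_{\kappa/\iota}(\pm E)$ lie in $\ZZ_2$. If $\kappa$ is a $2$-core, then $s_\kappa$ involves only odd power sums. Hence $s_\kappa(E)$ is the reciprocal of the hook product, which is a unit.

Let $(A,B)$ be the $2$-quotient of $\lambda$, and let $\kappa=\kappa(\mu,\nu)$ be the partition with the $2$-core of $\lambda$ and with $2$-quotient $(\mu,\nu)$. Given $p$, put $\tilde p_k=(p_{2k}-p_1^{2k})/2$, so that $p=(p_1^k)_k+(0,2\tilde p_1,2\tilde p_2,\dots)$. The addition formula and Littlewood's formula \cite[I.5, Example 24]{Mac} give
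\begin{equation}\label{eq:split}
s_{\lambda/\iota}(p)=c\sum_{\mu,\nu}c^\iota_{\mu|\nu}\,p_1^{|\kappa|-|\iota|}s_{A/\mu}(\tilde p)\,s_{B/\nu}(\tilde p),\qquad c^\iota_{\mu|\nu}=\pm\frac{s_{\kappa/\iota}(E)}{s_{\kappa(0,0)}(E)}\in\ZZ_2 .
\end{equation}
Here $c\in\ZZ_2^\times$, and the sign is the $2$-sign of $\kappa$. We omit $\iota$ when $\iota=0$. Put $\|p\|_\lambda=\max_\mu|s_{\lambda/\mu}(p)|$. The matrix $[s_{\kappa/\iota}(E)]$ is integral and unitriangular, so
\begin{equation}\label{eq:norm}
\|p\|_\lambda=\|\tilde p\|_A\,\|\tilde p\|_B\qquad\text{if }p_1=1.
\end{equation}

\begin{lem}\label{lem:dom}
If $p_1=1$, $v(p_2-1)<1$ and $v(p_k)\ge k-2$ for $k\ge4$, then $|s_\lambda(p)|=\|p\|_\lambda$.
\end{lem}

\begin{proof}
We use induction on $|\lambda|$. The number $\varrho=1/\tilde p_1$ has $v(\varrho)>1$, and $v(\tilde p_k)=-2$ for $k\ge2$. Hence $(\varrho^k\tilde p_k)_k$ satisfies the hypothesis again, and $s_{X/\mu}(\tilde p)=O(\varrho^{|\mu|}s_X(\tilde p))$ for $X=A,B$. So the term $\mu=\nu=0$ strictly dominates in \eqref{eq:split} for $\iota=0$, and \eqref{eq:norm} applies.
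\end{proof}

\begin{lem}\label{lem:base}
Let $v(u-1)\ge1$ and $t\notin\CU$. On the closed unit disc about $t$, the norm $\|\xi\|$ is constant and equals $\max\{|\tau|,|\xi_1|\}$. If $\tau(t)=0$, then $v(u-1)\ge2$ and $t\in K$.
\end{lem}

\begin{proof}
If $v(u-1)=1$, then $v(u^2+1)<3$. This gives $v(\varrho^2\tilde p_2-1)<1$, and the previous proof shows that $|\tau|=\|\xi\|$ on the disc. So $\tau$ has no zeros there, and its modulus is constant.

Let $v(u-1)>1$, and put $z=\tilde p_1=(u-1)/2$. Apply \eqref{eq:split} to $X\in\{A,B\}$ and the sequence $\tilde p$. The resulting sequence $\hat p$ has $v(\hat p_1)=-4$ and $v(\hat p_k)\ge-2-2k$, so Lemma \ref{lem:dom} applies to it after rescaling. If $X^\circ$ is the $2$-core of $X$, we obtain
$$
s_{X/\iota}(\tilde p)=c_X(t)\Big(z^{|X^\circ|-|\iota|}s_{X^\circ/\iota}(E)+\sum_{j\ge1}O\big(4^jz^{|X^\circ|+2j-|\iota|}\big)\Big).
$$
Only nonnegative powers of $z$ occur, and the polynomial $c_X$ does not vanish. If $|z|>1$, then $\iota=0$ strictly dominates, and again $|\tau|=\|\xi\|$. If $|z|\le1$, then $\xi$ is, up to a factor of constant modulus, congruent modulo $4$ to the vector of $\kappa(A^\circ,B^\circ)$, which has norm $1$. We may therefore assume, for the first claim, that $\lambda$ is a $4$-core.

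Let $Y$ be the span of the $m$ polynomials $\sum_jh_{l-j}(p)y^j/j!$, $l\in I$. Its Pl\"ucker coordinates in the basis $y^j/j!$ are the $\xi_\mu$. With $\partial=d/dy$, each of these polynomials is an eigenfunction of $y\partial+\sum p_k\partial^k$. Since $\lambda$ is a $4$-core, $\partial^4Y\subset Y$. Hence $Y$ is invariant under $\Lambda=y\partial+\partial+u\partial^2$ and under
$$
\tfrac12(\Lambda^2+\Lambda-u^2\partial^4)=\tbinom{y\partial+1}{2}+(y\partial+1)\partial+\big(uy\partial+\tfrac{1+3u}2\big)\partial^2+u\partial^3 .
$$
Both operators are integral in our basis, because $u\equiv1\pmod 2$. So the set of the $m$ orders of vanishing of the reduction of $Y$ is closed under subtracting $2$ and $3$, whenever the result is nonnegative. This set must be $\{0,\dots,m-1\}$ or $\{0,\dots,m-2,m\}$, which means that $\tau$ or $\xi_1$ has modulus $\|\xi\|$.

Finally, a zero of $\tau$ is a simple zero of its reduction by \eqref{eq:euler}, so it lies in $K$ by Hensel's lemma.
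\end{proof}

It remains to study $\CU$. The next lemma puts \eqref{eq:split} in a form suited to induction.

\begin{lem}\label{lem:vertex}
There are signs $\varepsilon_A=-\varepsilon_B$ and admissible sequences $\omega^A,\omega^B$ with the following property. Let $\xi^X_\mu$ be the polynomials defined by $X$ and $\omega^X$, and put
$$
\varrho_X=\frac2{u-\varepsilon_X},\qquad T_X=\frac{\omega_2u^2-\varepsilon_X}{(u-\varepsilon_X)^2},\qquad N=c\,\varrho_A^{-|A|}\varrho_B^{-|B|}.
$$
Then
\begin{equation}\label{eq:vertex}
\xi_\iota(t)=N(t)\sum_{\mu,\nu}C^\iota_{\mu|\nu}(t)\,\xi^A_\mu(T_A)\,\xi^B_\nu(T_B),
\end{equation}
where $C^\iota_{\mu|\nu}\in\QQ_2(t)$ has valuation at least $\min\{|\mu|,4\}+\min\{|\nu|,4\}$ whenever $v(u-1)=1$. For $|\mu|,|\nu|\le3$ we have $C^\iota_{\mu|\nu}=c^\iota_{\mu|\nu}\varrho_A^{|\mu|}\varrho_B^{|\nu|}$ with new constants $c^\iota_{\mu|\nu}\in\ZZ_2$. Here $c_{0|0}=1$, the numbers $c_{1|0}$ and $c_{0|1}$ are odd, and $c_{1|1}$, $c_{2|0}+c_{11|0}$ and $c_{0|2}+c_{0|11}$ are even.
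\end{lem}

\begin{proof}
Consider first the constants in \eqref{eq:split}. The Murnaghan--Nakayama rule for $p_2s_\kappa$ shows that $c_{\mu|\nu}$ is the sum of the constants obtained by adding one box to $\mu$ or to $\nu$. In particular $c_{1|0}+c_{0|1}=1$, and we may assume that $c_{1|0}$ is even. Moving the top bead of one runner of the abacus of a $2$-core to the top of the other gives a $2$-core. Hence the three-term Pl\"ucker relation shows that $c_{1|0}c_{0|1}\pm c_{1|1}$ is odd. It follows that $c_{1|1}$ and $c_{2|0}+c_{11|0}$ are odd, and that $c_{0|2}+c_{0|11}$ is even.

Now substitute $s_{A/\mu}(\tilde p)=\sum_{\mu'}s_{A/\mu'}(\tilde p+E)s_{\mu'/\mu}(-E)$. This reverses the parities of $c_{1|0}$, $c_{1|1}$ and $c_{2|0}+c_{11|0}$, as required. The partition $X$ is now evaluated at $p^X_k=(p_{2k}-\varepsilon_X)/2$, with $\varepsilon_A=-1$ and $\varepsilon_B=1$. The rescaled sequence $(\varrho_X^kp^X_k)_k$ has entries $1$, $2T_X$ and $\omega_j^X(u)(2T_X)^{2^{j-1}}$, where
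$$
\omega^X_j(u)=2^{2^{j-1}-1}(\omega_{j+1}u^{2^j}-\varepsilon_X)(\omega_2u^2-\varepsilon_X)^{-2^{j-1}},\qquad j\ge2.
$$
Put $\omega^X_j=\omega^X_j(1)$. Since $u^2-1=O(2)$, we have $\omega^X_j(u)-\omega^X_j=O(2^{j+2})$. The difference of the two sequences therefore has $h_1=h_2=h_3=0$ and $h_k=O(4)$ for $k\ge4$. By the addition formula,
$$
s_{X/\mu}(p^X)=\varrho_X^{|\mu|-|X|}\Big(\xi^X_\mu(T_X)+\sum_{|\mu'|\ge4}O(\pi^4)\,\xi^X_{\mu'}(T_X)\Big),
$$
with coefficients in $\QQ_2(t)$. This gives \eqref{eq:vertex}.
\end{proof}

The statement of Lemma \ref{lem:vertex} is symmetric in $A$ and $B$, and we shall interchange them freely.

\subsection{Lemmas on $2$-adic fields}

Let $F$ be a finite extension of $K$, with a fixed uniformizer $\varpi$. We call $x\in F$ \emph{odd} if $v(x)/v(\varpi)$ is an odd integer. If $x=\sum x_j\varpi^j$ with Teichm\"uller coefficients, put $\delta x=\sum jx_j\varpi^j$. Then $\delta x=O(x)$, and $\delta x\asymp x\neq 0$ exactly when $x$ is odd. The map $\delta$ is a derivation modulo $2$:
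$$
\delta(x+y)=\delta x+\delta y+O(2x,2y),\qquad \delta(xy)=x\,\delta y+y\,\delta x+O(2xy).
$$
If $w$ is odd, every $x\in F$ can be written as
\begin{equation}\label{eq:squares}
x=x_1^2+x_2^2w+O(2x),\qquad x_1,x_2\in F,\quad x_1^2=O(x),\quad x_2^2w=O(\delta x,2x).
\end{equation}
If $2x=o(\delta x)$, then $x-x_1^2$ is odd and $x-x_1^2\asymp\delta x$.

For a finite extension $\bar F/F$ put $\fd=\delta_{\bar F}\varpi/\varpi$. Then $\delta_{\bar F}x=\fd\,\delta_Fx+O(2x)$ for $x\in F$. The element $\fd\varpi/\bar\varpi$ generates the different, where $\bar\varpi$ is the uniformizer of $\bar F$. Hence $\operatorname{Tr}_{\bar F/F}y=O(\fd y)$ for $y\in\bar F$; see \cite[Chapters III and V]{Se}.

\begin{lem}\label{lem:galois}
Let $F/F_0$ have degree $4$, with $F_0\supset K$. Let $\theta\in F$ be odd, and let $\sigma$ run over the three nontrivial $F_0$-embeddings of $F$. Then $e_\sigma:=(\sigma\theta-\theta)/\theta=o(1)$. For each $x\in F$ there is $x^\flat=O(x/\theta)$ with
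$$
\sigma x-x=x^\flat(\sigma\theta-\theta)+O(xe_\sigma^2),\qquad \delta x=O(\theta x^\flat,xe_\sigma,2x).
$$
If $x$ is odd, then $x^\flat\asymp x/\theta$.
\end{lem}

\begin{proof}
Write $x=\Pi_x(\varpi)$, with $\Pi_x$ of degree at most $3$ over $F_0$. Each term is $O(x)$, and $\varpi\Pi_x'(\varpi)\asymp x$ if $x$ is odd. Also $\sigma\varpi/\varpi-1=o(1)$, and the product of these three numbers is $\asymp\fd$. Take $x^\flat=\Pi_x'(\varpi)/\Pi_\theta'(\varpi)$ and use Taylor's formula.
\end{proof}

\begin{lem}\label{lem:defect}
Let $P(X)=X^2+kX-\tilde w\in F[X]$, where $\tilde w$ is odd and $a=v(\tilde w)\ge-1$, and let $a<\ell\le\min\{2,2v(k)\}$. Let $\Psi\in F(X)$ be $O(M)$ on the set $v(P)\ge\ell$. Expand $\Psi=\sum_j(x_j+y_jX)P^j$, and let $\Psi_P$ be the derivative of this series with respect to $P$. Let $\zeta$ be a zero of $\Psi$ in this set at which
$$
M=o(\tilde w\Psi_P)\quad\text{and}\quad 2\zeta M=o(\pi^\ell\Psi').
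$$
Then in $\bar F=F(\zeta)$ we have
$$
2=o(\fd),\qquad v(\delta\zeta)\le v(\zeta\pi^\ell\Psi_P/M),\qquad \fd\asymp\delta\zeta\cdot\Psi'/(\tilde w\Psi_P).
$$
\end{lem}

\begin{proof}
The set is a disc of radius $|\pi^{\ell/2}|$, on which $v(X)=a/2\notin v(F^\times)$. Hence there is no cancellation between the terms $x_jP^j$ and $y_jXP^j$, and each of them is $O(M)$.

The minimal polynomial $\Pi$ of $\zeta$ over $F$ has even degree $2l$. All its roots lie in the disc, so its norm there is $|\pi^{\ell l}|$. As $\Pi$ divides $\Psi$, we get $\Psi'(\zeta)=O(\Pi'(\zeta)M\pi^{-\ell l})$. Euler's formula $\operatorname{Tr}(\zeta P(\zeta)^{l-1}/\Pi'(\zeta))=1$ now gives $\pi^\ell\Psi'/(\zeta M)=O(\fd)$. In particular, $2=o(\fd)$.

Apply $\delta$ to $\sum_j(x_j+y_j\zeta)P(\zeta)^j=0$. We have $\delta(P(\zeta))=P'(\zeta)\delta\zeta-\delta\tilde w+o(\fd\tilde w)$ and $\delta\tilde w\asymp\fd\tilde w$. Therefore
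$$
\Psi'\,\delta\zeta=\Psi_P\,\delta\tilde w\,(1+o(1))+O(\fd M)\asymp\fd\tilde w\Psi_P .
$$
Together with the lower bound for $|\fd|$, this proves the lemma.
\end{proof}

\subsection{The induction statement}

For a zero $t$ of $\tau$, define $r\in[0,\infty]$ by $|\xi_1(t)|=|\pi|^r\|\xi(t)\|$. Suppose that $t$ lies in a finite extension $F$ of $K$ in which
\begin{equation}\label{eq:defect}
t=f^2+w,\qquad w\text{ odd},\qquad -1\le a:=v(w)<1,\qquad v(f-f_*)\ge-\tfrac14 .
\end{equation}

We say that $t$ has \emph{type} (a) if $a<2/3$ and $v(\delta(f-f_*))>3a/2-1$. In this case we put $b=\min\{0,a/2,v(\delta(f-f_*))\}$.

We say that $t$ has \emph{type} (b) if $a\ge2/3$ and the following conditions hold.
\begin{enumerate}[\rm (b1)]
\item $11/12\le r<5/4$, and $r=1$ if $a\ge3/4$.
\item $v(\delta(f-f_*))\ge b$ for a number $b$ with $a-5/6<b<1/4$.
\item $F$ has degree $4$ over a field $F_0\supset K$, and the three differences $h_\sigma=\sigma t-t$ are distinct, nonzero and $O(\pi^{23/24})$.
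\item There is an odd $\theta\in F$ with $v(\theta)=1/2+b$, and there are constants $c_1,c_2$ with $v(c_1)=-2-r$ and $v(c_2)=-1/2$, such that
$$
\sigma\theta-\theta=d_\sigma(1+o(1)),\qquad \sigma f-f=c_2d_\sigma(1+o(1)),\qquad d_\sigma:=c_1h_\sigma^4 .
$$
If $r=1$, then also $\sum_\sigma(\sigma\theta-\theta)h_\sigma^{-2}=O(\pi^{-11/12})$.
\end{enumerate}
For both types we have
\begin{equation}\label{eq:ab}
-\tfrac12\le b\le\min\{\tfrac14,\tfrac a2\},\qquad a-b<\tfrac56 .
\end{equation}
(For type (a), use $b>3a/2-1$ if $a\ge1/3$, and $v(f-f_*)\ge-1/4$ otherwise.)

\begin{prop}\label{prop:ind}
Let $\omega$ be admissible and $v(u-1)\ge1$. Then
\begin{enumerate}[\rm (I)]
\item $\max\{|\tau(t)|,|\pi\xi_1(t)|\}>|\pi|^{7/3}\|\xi(t)\|$;
\item $|\xi_\mu(t+h)-\xi_\mu(t)|\le\max\{|\pi\xi_\mu'(t)|,|\pi|^2\|\xi(t)\|\}$ for $h=O(\pi)$ and all $\mu$;
\item if $\tau(t)=0$, then $t$ has type {\rm(a)} or {\rm(b)}, and $a<3/4$ if $r>1$.
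\end{enumerate}
\end{prop}

Theorem \ref{thm:2adic} follows from (I), \eqref{eq:euler} and Lemma \ref{lem:dom}. For $t\notin\CU$ the proposition follows from Lemma \ref{lem:base}: a zero has $r=0$, and it has type (a) with $F=K$, $f=f_*$ and $a=-1$.

For $t\in\CU$ we use induction on $|\lambda|$, the empty partition being trivial. From now on we assume Proposition \ref{prop:ind} for all smaller partitions and all admissible $\omega$. The results of the next two subsections are then available for $\lambda$ and also for every smaller partition.

\subsection{Local expansions}

Every unit of $\ZZ_2$ is a square in $K$, so we can write
$$
T_A=Z^2+T_*,\qquad Z=\sqrt{\omega_2-\varepsilon_A}\,\Big(\frac1{u-\varepsilon_A}+\frac{\varepsilon_A\omega_2}{\omega_2-\varepsilon_A}\Big),\qquad T_*\in2\ZZ_2 .
$$
We use $Z$ as a coordinate on $\CU$. The following facts are checked by substituting $u=i+2y$, $v(y)\ge-1/2$. On $\CU$ we have $v(2T_X-1)\ge1$ and
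\begin{equation}\label{eq:units}
\frac{dZ}{dt}=1+O(\pi),\qquad \frac{2Z}\pi,\ \frac{\varrho_X}\pi=1+O(\pi^{1/2}),\qquad -\frac{dT_X/dt}{2\varrho_XT_X}=1+O(\pi^3).
\end{equation}
The value of $Z$ at $t=i/2$ is $f_*+O(1)$. The difference
$$
H:=T_B-T_A=\pm2(u^2+1-2\omega_2u^3)/(u^2-1)^2
$$
is $O(\pi)$, and it is $O(\pi^{3/2})$ if $v(Z-f_*)\ge-1/4$. As a function of $Z$, it satisfies
\begin{equation}\label{eq:H}
H(Z+\Delta)-H(Z)=2\Delta(1+O(\pi))+O(2\Delta^2),\qquad \Delta=O(1).
\end{equation}
The bounds for $N$, $C^\iota_{\mu|\nu}$ and $dt/dZ$ persist on open discs of radius $|\pi|^{-1}$. So their $j$-th Taylor coefficients are smaller by the factor $\pi^j$.

Fix $t_0\in\CU$, with coordinate $Z_0$. Let $m_X$ be the larger in modulus of $\tau^X(T_X)$ and $\varrho_X\xi^X_1(T_X)$ at $t_0$. Let $\eta\in\{1/3,3/8\}$ be such that $|m_X|>|\pi|^{3-2\eta}\|\xi^X(T_X(t_0))\|$ for $X=A,B$. By (I) we may always take $\eta=1/3$. The sign $\equiv$ denotes congruence modulo $o(\pi^\eta)$. Put
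$$
\alpha_\mu(\varphi)=\varrho_A(t_0)^{\min\{|\mu|,4\}}\,\xi^A_\mu(T_A(t_0)+\pi\varphi)/m_A ,
$$
and define $\beta_\nu$ from $B$ in the same way. By (II), \eqref{eq:euler} and \eqref{eq:small}, on $|\varphi|\le1$ we have
\begin{equation}\label{eq:alpha}
\begin{array}{c|ccccc}
|\mu|&0&1&2&3&\ge4\\ \hline
\alpha_\mu&o(\pi^{2\eta-1})&O(1)&o(\pi^\eta)&o(\pi^{2\eta})&o(\pi^{1+2\eta})\\
\alpha_\mu-\alpha_\mu(0)&&o(\pi^{2\eta})&o(\pi^{2\eta})&o(\pi^{1+2\eta})&
\end{array}
\end{equation}
and
\begin{equation}\label{eq:alpha0}
\alpha_0'-\alpha_0'(0)=o(\pi^{2\eta}),\qquad \alpha_0'(0)=\alpha_1(0)+O(\pi^{1/2}).
\end{equation}
In particular, \eqref{eq:norm} gives $\|\xi(t_0)\|=|N(t_0)m_Am_B|$.

The operator $\partial_{2k}$ acts on \eqref{eq:vertex} by applying $\partial_k$ to the functions $s_{X/\mu}(p^X)$ in the proof of Lemma \ref{lem:vertex}. Relative to their norm, $\partial_k=o(\pi^{5/3})$ for $k\ge4$, by \eqref{eq:alpha}. Euler's identity for $p^X$ then gives $\partial_2=(u-1)\partial_1+o(\pi^{5/3})$ on these functions. Hence, after scaling to $\|\xi(t_0)\|=1$,
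\begin{equation}\label{eq:d4}
\partial_4\xi_\iota=(u-1)\partial_2\xi_\iota+o(\pi^{5/3})\quad\text{for all }\iota .
\end{equation}
So the error in \eqref{eq:link} is $O(\tau,\tau',\pi)$ on $\CU$. Since $H=O(\pi)$, either both points $T_X(t_0)$ lie in $\CU$ or neither does. Applying \eqref{eq:link} or Lemma \ref{lem:base} to $A$ and $B$, we get
\begin{equation}\label{eq:second}
\tfrac12\alpha_0''(0)\equiv e\,\alpha_1(0),\qquad \tfrac12\beta_0''(0)\equiv e\,\beta_1(0),
\end{equation}
with the same $e\in\{0,1\}$.

Write $Z=Z_0+\Delta$, and put
$$
\varphi=\Delta(\Delta+2Z_0)/\pi,\qquad \Phi_\iota=\xi_\iota/(Nm_Am_B),\qquad \Phi=\Phi_0 .
$$
We regard $\Phi_\iota$ as a function of $\Delta$. In \eqref{eq:vertex}, the argument of $\alpha_\mu$ is $\varphi$, and that of $\beta_\nu$ is $\varphi+(H(Z)-H(Z_0))/\pi$. Consider the disc
$$
\DD=\{v(\varphi)\ge1/6\}=\{v(\Delta)\ge7/12\}.
$$
On $\DD$, Taylor's formula and \eqref{eq:H} give
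\begin{equation}\label{eq:GL}
\Phi_\iota=G(\varphi)+\pi\Delta L(\varphi)+O(\pi\Delta^2),\qquad L=O(1).
\end{equation}
Here $G=\sum G_j\varphi^j$ is obtained by freezing the $C^\iota_{\mu|\nu}$ at $t_0$ and giving $\beta_\nu$ the argument $\varphi$, and $\pi\Delta L$ is the first order correction. The weaker form $\Phi_\iota=G+O(\pi\Delta)$ holds on every disc $v(\varphi)\ge l\ge0$ on which $\alpha_0$ and $\beta_0$ are $O(1)$. By \eqref{eq:alpha}--\eqref{eq:second},
\begin{equation}\label{eq:Gj}
G_j=O(1)\ \ (j\le3),\qquad G_j=o(\pi^{2\eta-1})\ \ (j\le7),\qquad G_j=o(\pi^{4\eta-2})\ \ (\text{all }j).
\end{equation}
For $\Delta=O(\pi)$ we get $\Phi_\iota(\Delta)-\Phi_\iota(0)=G_1\varphi+O(\pi^2)$, while $\Phi_\iota'(0)=(2Z_0/\pi)G_1+O(\pi)$. \emph{This proves} (II) \emph{for} $\lambda$.

From now on $G$ and $L$ belong to $\iota=0$, and $\alpha_\mu$, $\beta_\nu$ are evaluated at $0$ unless a disc or another point is specified. The parities in Lemma \ref{lem:vertex} give
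\begin{equation}\label{eq:leading}
\Phi(0)\equiv\alpha_0\beta_0+\alpha_0\beta_1+\alpha_1\beta_0,\qquad \Phi'(0)\equiv\alpha_0\beta_1+\alpha_1\beta_0 .
\end{equation}
Suppose that both are $o(1)$. Then $\alpha_0,\beta_0=o(1)$ and $\alpha_1=\beta_1=1$, and we find
\begin{equation}\label{eq:deg}
\begin{gathered}
G_2\equiv1+e(\alpha_0+\beta_0),\qquad G_3=\tfrac12(\alpha_0'\beta_0''+\alpha_0''\beta_0')+o(\pi^{2\eta})\equiv0,\\
L(0)\equiv1+\beta_0,\qquad L'(0)=1+o(1).
\end{gathered}
\end{equation}
In $L$, the shift of the argument of $\beta_0$ contributes $(1+\alpha_0)\beta_0'$, and the variation of the $\varrho_X$ contributes $\alpha_0+\beta_0$, to this accuracy.

\subsection{Four close zeros}

\begin{lem}\label{lem:quartic}
Let $t_0\in\CU$ be a zero of $\tau$ with $1/3<r\le\infty$. Then $\alpha_0,\beta_0=o(\pi^{1/6})$, and $\Phi=\pi^{-2}QU$ on $\DD$, where $Q=Z^4+q_3Z^3+q_2Z^2+q_1Z+q_0$ has all its zeros in $\DD$ and $|U|=1$. Define $R$ and $\Theta$ by
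\begin{equation}\label{eq:Q}
Q(Z_0+\Delta)=\Delta^4+(q_3+4Z_0)\Delta^3+\pi^2\Theta\Delta^2+\pi^2R\,\Delta\Big(1+\frac{\Delta}{2Z_0}\Big),
\end{equation}
so that $v(R)=r$. Let $\hR$ be the larger in modulus of $R$ and $\pi$. Then $v(q_3)=2$, $\Theta^2=O(\hR)$, and
\begin{equation}\label{eq:centre}
q_3Z_0^2+q_1=-8Z_0^3-2\pi^2Z_0\Theta+O(\pi^4).
\end{equation}
If $r\ge2/3$, then moreover $U(Z_0)=1+O(\pi^\eta)$, $U'(Z_0)=O(\pi^{1/3})$, $U'=O(\pi^{-1/6})$ on $\DD$, and
$$
\alpha_0,\beta_0=O(\pi^\eta,\hR^{1/2}),\qquad \Theta^2=c^{21}_{1|1}R+O(\pi^{1/3}\hR).
$$
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:leading}. On $\DD$ the term $G_2\varphi^2$ dominates in \eqref{eq:GL}, and $\Phi-G$ is smaller by the factor $\pi^{5/4}$. Write $G=\varphi(\varphi-\varphi_1)V(\varphi)$, where $\varphi_1=O(\hR)$ and $V$ is a unit. Then
$$
V(0)=G_2+G_3\varphi_1+\cdots,\qquad V'(0)=G_3+G_4\varphi_1+\cdots .
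$$
Weierstrass preparation gives $U=V(\varphi)+O(\pi^{5/4})$ and $\pi^{-2}Q=\varphi(\varphi-\varphi_1)+O(\pi^{19/12})$ on $\DD$. The claims on $U$ now follow from \eqref{eq:Gj} and \eqref{eq:deg}. For every $r>1/3$ we also get $U'(Z_0)=o(1)$.

The disc $\DD$ is invariant under $Z\mapsto-Z$, and $\varphi$ is even in $Z$. For a function $\Psi$ of $Z$ put $\Psi^-=(\Psi(Z)-\Psi(-Z))/(2Z)$; this is a function of $\varphi$. Then $U^-=O(\pi^{2/3})$, and
\begin{equation}\label{eq:odd}
\pi^3\big(L(\varphi)+O(\pi^{7/12})\big)=\pi^2\Phi^-=(q_3Z^2+q_1)U+Q(-Z)U^- .
\end{equation}
We have $Q(-Z_0)=O(\pi^4)$ and $Q'(-Z_0)=O(\pi^2\hR)$. Thus $q_3Z_0^2+q_1=O(\pi^3)$, and differentiating \eqref{eq:odd} at $Z_0$ gives $2Z_0q_3\asymp\pi^3L'(0)$. So $v(q_3)=2$. Setting $\Delta=-2Z_0$ in \eqref{eq:Q} gives \eqref{eq:centre}.

Since $(u-1)/2=1/(2Z_0)+O(1)$, formula \eqref{eq:link} becomes
$$
\Theta\,U(Z_0)=\Phi_2(0)(1+O(\pi))+O(\hR).
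$$
By \eqref{eq:plucker} and \eqref{eq:small}, $\Phi_2^2=\Phi_1\Phi_{21}+O(\hR^{3/2})$ at $t_0$. Hence $\Theta^2=O(\hR)$.

Let $r\ge2/3$. Comparing \eqref{eq:centre} with \eqref{eq:odd} at $Z_0$ gives $L(0)=1+O(\pi^\eta,\hR^{1/2})$. This bounds $\beta_0$ by \eqref{eq:deg}, and then $\alpha_0$ by \eqref{eq:leading}. Consequently $\Phi_{21}(0)=c^{21}_{1|1}+O(\pi^{1/3})$, which gives the formula for $\Theta^2$.
\end{proof}

\begin{lem}\label{lem:locus}
Let $t_0\in\CU$ be a zero of $\tau$ with $11/12\le r<5/4$, and let $t_0+h_j$, $j=1,2,3$, be the other zeros in $\DD$. Put $d_j=-2Z_0h_j^4/(\pi^3R)$.
\begin{enumerate}[\rm (1)]
\item At the $j$-th zero, $\varphi=d_j(1+o(1))$. Also $23/24\le v(h_j)\le13/12$ and
$$
d_j=O(\pi^{11/12}),\qquad h_j=O(\pi^{-1/12}d_j),\qquad d_j=O(\pi^{-13/12}h_j^2).
$$
If $r=1$, then $h_j\asymp d_j\asymp\pi$.
\item Let $y_\mu=\xi_\mu/\xi_1$. The value $y_\mu(t_0)$ and the difference $y_\mu(t_0+h_j)-y_\mu(t_0)$ are $o(\pi^{-5/8})$ and $o(\pi^{-5/4}d_j)$ if $|\mu|=2$. They are $o(\pi^{-5/4})$ and $o(\pi^{-3/2}d_j)$ if $|\mu|=3$.
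\item At $t_0$ we have $\tau''/(2\tau')=-\sum_jh_j^{-1}+O(1)$ and
\begin{equation}\label{eq:locus}
\sum_{j=1}^3\Big(\frac{8u}{h_j^3}+\frac{36}{h_j^2}\Big)=\frac{1-u^2}{u^4}+o(\pi^{11/2-r}).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the Newton polygon of \eqref{eq:Q}, the valuations of the $h_j$ are $1,\frac{1+r}2,\frac{1+r}2$ if $r\le1$, and they all equal $\frac{2+r}3$ if $r\ge1$. At these zeros, the second and third terms of \eqref{eq:Q} are $o(\Delta^4)$. This gives (1), and also $d_j\asymp h_j$ for $r\ge1$.

(2) Differentiating \eqref{eq:GL} gives
\begin{equation}\label{eq:Phiprime}
\Phi'(\Delta)-\Phi'(0)=O\big(G'(\varphi)-G'(0),\ \pi\varphi,\ \pi\Delta\big)\quad\text{on }\DD .
\end{equation}
So between the two zeros each $\Phi_\mu$ changes by $O(d_j)$, and $\Phi_1$ changes by $O(\pi d_j,\pi h_j)=o(\pi^{-3/2}R^2d_j)$. Now use $\Phi_1\asymp R$, $r<5/4$, and $\Phi_\mu^2=O(R)$ for $|\mu|=2$.

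(3) Let $x=x(p_2,p_4,\dots)$ be the zero of $s_\lambda(x,p_2,p_4,\dots)$ that equals $1$ at the sequence belonging to $t_0$. Schur functions are tau functions of the KP equation, so this simple zero satisfies the Calogero--Moser equation \cite{Kr}
$$
\partial_2^2x=-8\sum(x-x_j)^{-3},
$$
where $x_j$ runs over the other zeros with multiplicity. (This is the coefficient of the pole of order three in the KP equation, so the $x_j$ need not be simple.) Homogeneity gives $(p_2\partial_2+\CD)x=x$, and hence $p_2^2\partial_2^2x=\CD^2x-x$. The $x_j$ are $-1$, the point $0$ with some multiplicity $n_0$, and $\pm(t_0/(t_0+h))^{1/2}$, where $t_0+h$ runs over all other zeros of $\tau$. Summing over the pairs gives the exact identity
\begin{equation}\label{eq:exact}
u^2\sum_h\Big(\frac{8u^3}{h^3}+\frac{36u^2}{h^2}+\frac{48u}h+16\Big)+u^2(1+8n_0)=1-\CD^2x .
\end{equation}

Scale to $\|\xi\|=1$, and let $D$ be $\CD$ with frozen coefficients. Then $\CD^2x=D^2x+O(8/R)$ and
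$$
\xi_1Dx=-D\tau,\qquad -\xi_1D^2x=D^2\tau+2D\xi_1\,Dx+\partial_1\xi_1\,(Dx)^2 .
$$
By \eqref{eq:small} and \eqref{eq:d4}, $\partial_1\xi_1=O(R)$, and both $\partial_4\tau$ and $\partial_4^2\tau$ are $O(\pi^{5/3})$. So $D\tau=O(\pi^{11/3})$ and $D^2\tau=O(\pi^{17/3})$, which gives $\CD^2x=O(\pi^{17/3-r})$.

Let $S_k=\sum h^{-k}$, summed over the zeros outside $\DD$. Divide $\tau(t_0+h)$ by its four linear factors in $\DD$, and normalize the quotient as $1+e_1h+e_2h^2+\cdots$. This is a unit on $\DD$ with logarithmic derivative $-\sum_kS_{k+1}h^k$. The bounds on $U'$ give
$$
S_1=O(\pi^{1/3}),\qquad S_2=S_1^2-2e_2=O(\pi^{2/3}),\qquad S_3=O(\pi^{-4/3}).
$$
The first claim follows. These zeros contribute $O(\pi^{14/3})$ to \eqref{eq:exact}, and $14/3>11/2-r$. This proves \eqref{eq:locus}.
\end{proof}

If $t_0\in\CU$ is a zero with $r\le1/3$, then $G_1\varphi$ dominates in \eqref{eq:GL} on the disc $v(\Delta)\ge23/24$. So $\tau$ has only two zeros in that disc.

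\subsection{Comparison of the zeros of $\tau^A$ and $\tau^B$}

Let $t_0\in\CU$ be a zero of $\tau$. We write $T_X^0$ for a zero of $\tau^X$ nearest to $T_X(t_0)$, and $r_X$ for its invariant $r$. The symbols $F,f,w,a,b$ now refer to $T_A^0$. If $T_A(t_0)-T_A^0=O(\pi)$, then $Z_0^2=f^2+w+O(\pi)$. Since $2f\asymp\pi$, it follows that
$$
\zeta:=Z_0-f\quad\text{satisfies}\quad v(\zeta)=a/2\notin v(F^\times).
$$
If $r>1/3$, then $\alpha_0$ and $\beta_0$ are isometries on $v(\varphi)\ge1/9$, by \eqref{eq:alpha}--\eqref{eq:second}. So $T_X^0$ is the only zero of $\tau^X$ within distance $|\pi|^{10/9}$ of $T_X(t_0)$, and the two distances are $|\pi\alpha_0|$ and $|\pi\beta_0|$.

\begin{lem}\label{lem:rigid}
Let $r\ge2/3$, and let $T_A^0$ have type {\rm(b)}. Then $R=R_0+o(\pi^{1/4}\hR)$ for some $R_0\in F$ such that
\begin{enumerate}[\rm (1)]
\item $v(R_0-c)\le1+b$ for every $c\in K$;
\item $\delta R_0=O(\pi^{1+b})+o(\pi^{1/4}\hR)$ if $r_A=1$.
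\end{enumerate}
\end{lem}

\begin{proof}
We write $\CE$ for any quantity that is $o(\pi^{1/4}\hR)$. The symbols $\sigma,\theta,h_\sigma,d_\sigma$ are those of (b3) and (b4) for $T_A^0$.

\emph{Step 1: the zero of $\tau^B$.} The point $T_A^0+H(f)\in F$ is within $O(\pi^{7/6})$ of $T_B(t_0)$. By the uniqueness just noted, $T_B^0\in F$. Put $\chi=T_B^0-T_A^0$ and $\chi_\sigma=\sigma\chi-\chi$. As $H(f)=O(\pi^{3/2})$, we have $\chi=O(\pi^{7/6})=o(h_\sigma)$. So $\tau^B$ has the three further zeros $T_B^0+h_\sigma+\chi_\sigma$. By the remark after Lemma \ref{lem:locus}, $r_B>1/3$, and then \eqref{eq:Q} gives $r_B=r_A<5/4$. Thus we may take $\eta=3/8$, and Lemma \ref{lem:locus} applies to both $T_A^0$ and $T_B^0$.

\emph{Step 2: a formula for $R$.} Let $t_1\in\DD$ satisfy $T_A(t_1)=T_A^0$. At $t_1$ we have $\varphi=O(\pi^{3/8},\hR^{1/2})$ by Lemma \ref{lem:quartic}, and $Z=f+O(\pi^{1/3})$. Formula \eqref{eq:Phiprime}, which holds for all $r$, and \eqref{eq:Gj} show that
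\begin{equation}\label{eq:Rt1}
\Phi'|_{t_1}=R+O(G_3\varphi^2)+\CE .
\end{equation}
Put $\psi=(H(f)-\chi)/\pi\in F$. By \eqref{eq:H}, $(T_B(t_1)-T_B^0)/\pi=\psi+O(\pi^{4/3})$, and this is $O(\pi^{1/3})$.

We compute $\Phi'|_{t_1}$ again, from \eqref{eq:vertex}. For this computation we evaluate $\alpha_\mu$, $\beta_\nu$ and $\varrho_X$ at $t_1$, and we replace $m_X$ by $\varrho_X(t_1)\xi_1^X(T_X^0)$, which changes $\Phi$ by a factor $1+o(\pi^{3/4})$. Then $\alpha_0=0$, $\alpha_1=1$ and $\beta_0=\psi+O(\pi^{1/2}\psi,\psi^2)+\CE$. The other $\beta_\nu$ differ from their values at $T_B^0$ by $o(\pi^{3/4})\psi+\CE$. By \eqref{eq:euler} and \eqref{eq:units}, differentiating a term $c_{\mu|\nu}\alpha_\mu\beta_\nu$ adds a box to $\mu$ or $\nu$, up to an error $\CE$. Terms with $|\mu|\ge4$ or $|\nu|\ge4$ are $\CE$. By \eqref{eq:euler},
$$
\alpha_2\pm\alpha_{11}=\pi+O(\pi^{3/2}),\qquad \beta_2\pm\beta_{11}=\pi+O(\pi^{3/2}).
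$$
So differentiating $\alpha_1$ or $\beta_1$ contributes only $\CE$, since $c_{1|1}$ is even. Also $c_{2|0}\alpha_2+c_{11|0}\alpha_{11}$ is a constant in $K$ up to $\CE$, since $c_{2|0}+c_{11|0}$ is even, and likewise for $\beta$. Collecting the remaining terms gives
\begin{equation}\label{eq:Rpsi}
\Phi'|_{t_1}=\psi+\Omega+O(\pi^{1/2}\psi,\psi^2)+\CE .
\end{equation}
Here $\Omega\in F$ is a constant $O(\pi)$ in $K$ plus a $\ZZ_2$-combination of the products
$$
\pi^2y^X_\mu,\qquad \pi^3y^X_\mu y^Y_\nu,\qquad \pi^4y^A_\mu y^B_{\mu'}\qquad(|\mu|=|\mu'|=3,\ |\nu|=2),
$$
where $\{X,Y\}=\{A,B\}$ and $y^X_\mu$ is evaluated at $T_X^0$. By Lemma \ref{lem:locus}(2),
\begin{equation}\label{eq:Omega}
\Omega=o(\pi^{3/4}),\qquad \sigma\Omega-\Omega=o(\pi^{1/2}d_\sigma).
\end{equation}
Since $G_3\varphi^2=o(\pi)$, we deduce from \eqref{eq:Rt1} and \eqref{eq:Rpsi} that $\psi=O(\hR)+o(\pi^{3/4})$. So the term $O(\pi^{1/2}\psi,\psi^2)$ is $\CE$.

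Next we show that $G_3\varphi^2=\CE$. We have $\chi=H(f)-\pi\psi$ with $\psi=O(\pi^{2/3})$, and $v(\theta)<3/4$. Lemma \ref{lem:galois}, \eqref{eq:H} and (b4) give
\begin{equation}\label{eq:chi}
\chi_\sigma=o(\pi^{11/12}d_\sigma)=o(\pi^{-1/6}h_\sigma^2).
\end{equation}
By Lemma \ref{lem:locus}(3), the values of $\pi(\tau^X)''/(2(\tau^X)')$ at $T_A^0$ and at $T_B^0$ differ by $o(\pi^{5/6})$. By \eqref{eq:alpha} and \eqref{eq:alpha0}, these values agree with $\alpha_0''/(2\alpha_0')$ and $\beta_0''/(2\beta_0')$ at $t_0$ up to $o(\pi^{3/4})$. So \eqref{eq:deg} gives $G_3=o(\pi^{3/4})$, which is enough.

Thus $R=R_0+\CE$ with $R_0=\psi+\Omega$. By \eqref{eq:H}, \eqref{eq:Omega} and (b4),
\begin{equation}\label{eq:chi2}
\chi_\sigma=2c_2d_\sigma(1+o(1))-\pi(\sigma R_0-R_0),\qquad 2c_2\asymp\pi^{3/2}.
\end{equation}

\emph{Step 3: the two locus equations.} Subtract \eqref{eq:locus} for $T_A^0$ from \eqref{eq:locus} for $T_B^0$. The change of $u$ by $2\chi$ is absorbed in the error term. Expanding in $\chi_\sigma/h_\sigma$, using \eqref{eq:chi}, and dividing by $8c_1$, we obtain
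\begin{equation}\label{eq:diff}
\sum_\sigma\frac{\chi_\sigma}{d_\sigma}(1+o(1))+\frac1{2c_1}\Big(\sum_\sigma\frac{\chi_\sigma}{h_\sigma^2}\Big)^2=o(\pi^{3/2}).
\end{equation}

Suppose that (1) fails. Then $\sigma R_0-R_0=o(\pi^{1/2}d_\sigma)$ by Lemma \ref{lem:galois}. By \eqref{eq:chi2}, the first sum in \eqref{eq:diff} is $3\cdot2c_2(1+o(1))\asymp\pi^{3/2}$. The second term has modulus at most $\max_\sigma|\pi d_\sigma|$, which is smaller. This is a contradiction.

Let $r_A=1$, so that $h_\sigma\asymp d_\sigma\asymp1/(2c_1)\asymp\pi$. If $R_0^\flat=O(\pi^{1/2},\pi\hR/\theta^2)$, then (2) follows from Lemma \ref{lem:galois}, because $\pi/\theta=o(\pi^{1/4})$. Otherwise that lemma and \eqref{eq:chi2} give
$$
\chi_\sigma=-\pi R_0^\flat(\sigma\theta-\theta)+\pi^2z_\sigma,\qquad z_\sigma=O(\pi^{1/2},\pi\hR/\theta^2),
$$
where $z_\sigma$ is both $o(R_0^\flat)$ and $o(1)$. The first sum in \eqref{eq:diff} is then $\asymp\pi R_0^\flat$. By (b4), $\sum\chi_\sigma h_\sigma^{-2}=O(\pi^{1/12}R_0^\flat,z_\sigma)$. Its square is $o(R_0^\flat)$, because $R_0^\flat=O(\hR/\theta)=o(\pi^{-1/12})$. So \eqref{eq:diff} forces $R_0^\flat=o(\pi^{1/2})$, a contradiction.
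\end{proof}

\subsection{Completion of the induction}

We keep the notation of the previous subsection. Put $\bar F=F(\zeta)$, which contains $t_0$, and let $\bar a=v(\delta\zeta)$, computed in $\bar F$. Note that $\bar a\ge a/2$.

\begin{lem}\label{lem:new}
Let $\tilde w\in F$ satisfy $v(\tilde w)=a$ and $\zeta^2-\tilde w=O(\pi,\pi\zeta)$. Suppose that
$$
2=o(\fd),\qquad \fd=O(\pi/\zeta),\qquad \fd\pi^b=o(\delta\zeta),\qquad \bar a<1,
$$
and that $\bar a\le(1+a)/2$ if $a<0$. Then $t_0=\bar f^2+\bar w$ as in \eqref{eq:defect}, with $v(\bar w)=\bar a$ and
$$
\bar f=f_1+\gamma\zeta+z,\qquad f_1,\gamma\in F,\quad \gamma=o(\pi^{-5/12}),\quad z=O(1,\pi^{a/4}).
$$
Moreover $\delta(\bar f-f_*)=O(\pi^{3/8},\gamma\,\delta\zeta,z)$. If $\bar a<2/3$, then $t_0$ has type {\rm(a)}. If $\zeta^2-\tilde w=O(\pi\zeta)$, then $v(z)=a/4$.
\end{lem}

\begin{proof}
We have $t(Z)-i/2=k_1(Z-Z_*)/(1+k_2(Z-Z_*))$, where $k_1,k_2,Z_*\in K$, $k_1\asymp1$, $k_2\asymp\pi$ and $Z_*=f_*+O(1)$. Since $\delta=O(\pi)$ on the integers of $K$, the element $t(f)-i/2=O(\pi^{-1/4})$ of $F$ has $\delta_F=O(\pi^b)$. Apply \eqref{eq:squares} to it and use $f_*^2=i/2$. This gives
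$$
t(f)=f_1^2+\gamma^2\tilde w+w_1,\qquad f_1-f_*=O(\pi^{-1/8}),\quad \gamma^2\tilde w=O(\pi^b),\quad w_1=O(\pi^{7/8}),
$$
with all terms in $F$. The bound for $\gamma$ follows from \eqref{eq:ab}. Put
$$
x=t_0-(f_1+\gamma\zeta)^2=\big(t(f+\zeta)-t(f)\big)+\gamma^2(\tilde w-\zeta^2)+w_1-2f_1\gamma\zeta .
$$
Then $x=O(1,\zeta)$, and $x\asymp\zeta$ if $\zeta^2-\tilde w=O(\pi\zeta)$. As $\zeta=O(\pi^b)$, we have
$$
\delta x=\delta\zeta\,(1+o(1))+O(\fd\pi^b,2)\asymp\delta\zeta .
$$
By \eqref{eq:squares} there is $z$ with $z^2=O(x)$ such that $x-z^2$ is odd and has valuation $\bar a$. The term $2(f_1+\gamma\zeta)z=O(\pi,\pi^{1+a/4})$ is smaller than this. So $\bar w=t_0-\bar f^2$ is as stated. If $x\asymp\zeta$, then $z^2\asymp\zeta$ provided $\zeta$ is not odd in $\bar F$, that is, provided $\bar a>a/2$. The last assertion of the lemma is to be read with this proviso, which holds whenever $\bar a\ge2/3$.

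The bounds for $\bar f-f_*$ and its $\delta$ follow term by term, since $\fd=o(\pi^{1/2})$ and $\fd\zeta=o(\delta\zeta)$. If $\bar a<2/3$, each of $0$, $\bar a-5/12$ and $a/4$ exceeds $3\bar a/2-1$, so $t_0$ has type (a).
\end{proof}

We now prove (III), together with $r<4/3$, for a zero $t_0\in\CU$.

\medskip\noindent\emph{Case 1: $r\le1/3$.} Put $l_X=v(T_X(t_0)-T_X^0)-1$, with $l_X=-\infty$ if $\tau^X$ is constant. By \eqref{eq:leading}, one of $\alpha_1,\beta_1$ is a unit. A polynomial $\Pi$ always has a zero within distance $|\Pi/\Pi'|$ of a given point. So we may name the partitions so that $l_A\ge\max\{l_B,0\}$.

Let $l=\min\{l_A,1/6\}$. We apply Lemma \ref{lem:defect} with $P(X)=(f+X)^2+T_*-T_A^0$, with $\ell=1+l$, and with $\Psi$ the constant multiple of $\Phi$ that is defined over $K$; the constant does not affect the estimates. The disc is $v(\varphi)\ge l$. Since $\Phi'=2Z\Phi_P+\Phi^-$ and $\Phi^-(Z_0)=O(\pi)$, we have $v(\Phi_P)=r-1$. Let $|M|$ be the norm of $\Phi$ on the disc, and put $\rho=r+l-v(M)$.

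If $l<1/6$, then $\alpha_0$ and $\beta_0$ have no zeros in the open disc, so their norms on the disc are their moduli at $0$. If $l=1/6$, they vary by $O(\pi^{1/6})$. Thus $M=O(1)$, and $\rho\le l$ if $r=0$.

Let $r>0$. Then \eqref{eq:leading} gives $v(\alpha_0)=v(\beta_0)=r/2$, so $l_X\ge r/2$ and $M=O(\pi^{r/2})$. If $r_A\le1$, then $\alpha_0$ has integral Taylor coefficients by (II), and $l_A=r/2$. The same holds for $B$. If both $r_X\le1$, it follows that $l=r/2$, $M=O(\pi^r)$ and $\rho\le l$. Otherwise we may assume $r_A>1$, so that $a<3/4$ by (III). If $l\le1/9$, then $\rho\le r/2+l\le2/9$. If $l\ge1/9$, then $M=O(\pi^{r+l},\pi^{4l-1/3})$ by \eqref{eq:Gj}, and $\rho\le1/3-l\le2/9$.

In summary, either $\rho\le l\le1/6$, or $\rho\le2/9$ and $a<3/4$. The hypotheses of Lemma \ref{lem:defect} read $\rho<1+l-a$ and $\rho<1+a/2$, and they hold. We get $\bar a\le\rho+a/2<2/3$ and $\fd\asymp\pi\,\delta\zeta/w$. By \eqref{eq:ab} and Lemma \ref{lem:new}, $t_0$ has type (a).

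\medskip\noindent\emph{Case 2: $r>1/3$.} The disc $\DD$ is given by $v(T_A-T_A^0)\ge7/6$, so $Q\in F[Z]$.

\emph{Step 1: approximation of $Z_0^2$ from $F$.} By \eqref{eq:centre}, $Z_0^2+2\pi^2f\Theta/q_3$ lies within $O(\pi^2,\pi^2\zeta)$ of $F$. Hence there is $g\in F$ with
$$
Z_0^2-g=O(\pi s),\qquad\text{where } s^2=\hR .
$$
If $r>2/3$ and $a\ge3/4$, we use a smaller $s$. In that case $T_A^0$ has type (b) and $r_A=1$. By Lemmas \ref{lem:quartic} and \ref{lem:rigid}(2) and by \eqref{eq:squares}, $\Theta^2$ is a square in $F$ up to $O(\pi^{1+b})+o(\pi^{1/4}\hR)$. So we can take $s^2$ of this size, keeping $s^2=O(\hR)$.

Put $\rho=v(s)-a/2$. We claim that
\begin{equation}\label{eq:rho}
\rho>\min\{r,\tfrac{11}{12}\}-\tfrac56,\qquad\text{and}\qquad 2\rho>b\ \text{ if }r\ge1 .
\end{equation}
For $r\le2/3$ this follows from $a<1$. For $a<3/4$ it follows from $2\rho>\min\{r,1\}-3/4$. In the remaining case, either this last inequality holds again, or $2\rho\ge1+b-a>\max\{1/6,b\}$.

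\emph{Step 2: the zero is simple.} Consider pairs $g,g_1\in F$ such that $g_1\zeta=O(s)$ and
$$
\theta:=(Z_0^2-g)/\pi-g_1\zeta=O(s).
$$
Step 1 provides one with $g_1=0$. Put
$$
P(X)=(f+X)^2-g-\pi g_1X=X^2+kX-\tilde w .
$$
Then $\tilde w=w+O(\pi)$ and $P(\zeta)=\pi\theta$. Write
$$
Q(f+X)=P^2+\pi(x_1+y_1X)P+\pi^2(x_0+y_0X),\qquad x_j,y_j\in F,
$$
and put $S=2\theta+x_1+y_1\zeta$ and $J=y_0+y_1\theta$. With $\Pi=\Delta^2+(2Z_0-\pi g_1)\Delta$, we have
$$
Q(Z_0+\Delta)=\Pi^2+\pi(S+y_1\Delta)\Pi+\pi^2J\Delta .
$$
Comparison with \eqref{eq:Q} gives $y_1\asymp\pi$ and
\begin{equation}\label{eq:S}
S=\frac{\pi R}{2Z_0}-\frac{4Z_0^2}\pi-\pi g_1^2+O(\pi\hR^{1/2}),\qquad R=\Big(\frac{2Z_0}\pi-g_1\Big)S+J .
\end{equation}
Here $\pi g_1^2=o(\hR)$, because $a<1$. So $S=O(\hR)$, with $S\asymp\hR$ unless $r=1$. Also $J=O(\pi,\hR g_1)$, with $J\asymp\pi$ if $\hR g_1=o(\pi)$.

Since $v(y_1\zeta)\notin v(F^\times)$, we have $v(S)\le1+a/2$. The same bound holds for $r$. Indeed, suppose $R=o(\pi\zeta)$, and take $g_1=0$. Then $\theta=o(\zeta)$, and \eqref{eq:S} shows that $R$ is an element of $F$ plus $2fy_1\zeta/\pi+o(\pi\zeta)$, which is impossible. Thus
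\begin{equation}\label{eq:lower}
r,\ v(S)\le1+a/2,\qquad\text{and}\qquad r,\ v(S)\le1+b\ \text{ for type (b) and }r\ge1 .
\end{equation}
The second statement follows from Lemma \ref{lem:rigid}(1), since $R=R_0+o(\pi^{5/4})$ and $S=R_0-\pi+o(\pi^{1+b})$ by \eqref{eq:rho} and \eqref{eq:S}. So $r$ and $v(S)$ are less than $4/3$ if $T_A^0$ has type (a), and less than $5/4$ if it has type (b).

\emph{Step 3: the new defect.} Let $\vartheta^2$ be the largest in modulus of $\hR^2$, $\pi\zeta$ and $\hR s$. We can choose the pair so that $\theta=O(\vartheta)$. Indeed,
\begin{equation}\label{eq:theta}
\theta^2+(x_1+y_1\zeta)\theta+x_0+y_0\zeta=0 .
\end{equation}
If $\vartheta=o(\theta)$, this gives $x_0=-\theta^2(1+o(1))$. Write $x_0=z_1^2+z_2^2\tilde w+O(2x_0)$ as in \eqref{eq:squares}. Then $\theta-z_1-z_2\zeta=o(\theta)$ and $z_2\zeta=O(s)$, so we have a better pair. The process stops because $v$ is discrete on $\bar F$.

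Apply Lemma \ref{lem:defect} with $\Psi=\pi^{-2}Q(f+X)$, $\ell=1+v(\vartheta)$ and $M=\vartheta^2$. Here $\Psi_P=S/\pi$ and $\Psi'=R$. The hypotheses hold because $k^2=O(\pi\hR)$, $\vartheta^2=O(S)$ and $\pi\zeta=O(R)$. We obtain
\begin{equation}\label{eq:abar}
\bar a\le v(S)+a/2-v(\vartheta),\qquad \fd\asymp\frac{\pi R\,\delta\zeta}{Sw}.
\end{equation}
If $r<11/12$, then \eqref{eq:rho} gives
$$
\bar a\le\max\Big\{\frac a2,\ r-\frac12+\frac a4,\ \frac{r-\rho}2+\frac a4\Big\}<\frac23 .
$$
If $r\ge11/12$, then $g_1=o(\pi^{1/12})$ and $\vartheta^2\asymp\pi\zeta$. So, by \eqref{eq:lower},
\begin{equation}\label{eq:abar2}
\bar a\le v(S)-\tfrac12+\tfrac a4<1 .
\end{equation}
In particular $\bar a<3/4$ unless $r=1$. If $r>1$ and $T_A^0$ has type (a), then $\bar a<2/3$.

We check the remaining hypotheses of Lemma \ref{lem:new}. We have $\zeta^2-\tilde w=\pi\theta-k\zeta=O(\pi,\pi\zeta)$, and this is $O(\pi\zeta)$ if $r\ge11/12$. If $a<0$, then $r<1$ and $\bar a\le(r+a)/2$. If $R=O(S)$, the conditions on $\fd$ follow from \eqref{eq:abar} and \eqref{eq:ab}. Otherwise $r=1$, and applying $\delta$ to $\tilde w=\zeta^2+O(\pi\zeta)$ gives $\fd=O(\pi/\zeta)$. In that case $v(\fd\pi^b/\delta\zeta)=2+b-a-v(S)$. By \eqref{eq:lower}, this is at least $1+b-3a/2>0$ for type (a), and at least $1-a>0$ for type (b). So the lemma applies, and $t_0$ has type (a) if $\bar a<2/3$.

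\emph{Step 4: type {\rm(b)}.} Let $\bar a\ge2/3$. Step 3 shows that (b1) holds. Put $\bar b=a/4$. Then (b2) follows from \eqref{eq:abar2} and from Lemma \ref{lem:new}, since $\gamma\,\delta\zeta=o(\pi^{1/4})$.

Now $y_0\asymp J\asymp\pi$, so \eqref{eq:theta} gives $\theta^2\asymp\pi\zeta$, that is, $v(\theta)=1/2+\bar b$. As $w$ is odd in $F$, it follows that $[\bar F:F]=4$, that $Q$ is irreducible over $F$, and that $\theta$ and $z$ are odd in $\bar F$. Lemma \ref{lem:locus}(1) gives (b3), with $F$ as the subfield.

Let $\Delta_\sigma=\sigma Z_0-Z_0=h_\sigma(1+O(\pi))$, and define $d_\sigma$ as in Lemma \ref{lem:locus}. Part (1) of that lemma and Lemma \ref{lem:galois} give
\begin{align*}
\sigma\theta-\theta&=\varphi(\Delta_\sigma)-g_1\Delta_\sigma=d_\sigma(1+o(1)),\\
\sigma\bar f-\bar f&=\gamma\Delta_\sigma+\sigma z-z=z^\flat d_\sigma(1+o(1)),\qquad z^\flat\asymp\pi^{-1/2}.
\end{align*}
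If $r=1$, then $\sum\Delta_\sigma^{-1}=-1/(2Z_0)-\Theta/R$ by \eqref{eq:Q}, and hence
$$
\pi\sum_\sigma\frac{\sigma\theta-\theta}{\Delta_\sigma^2}=3+(2Z_0-\pi g_1)\sum_\sigma\Delta_\sigma^{-1}=2+O(g_1,\Theta)=O(\pi^{1/12}).
$$
This proves (b4), and (III) is established.

\medskip\noindent\emph{Proof of} (I). Suppose that $\Phi(0)=O(\pi^{7/3})$ and $\Phi_1(0)=O(\pi^{4/3})$ at some $t_0\in\CU$. Then $G_1=O(\pi)$ and $G_2\asymp1$. By \eqref{eq:GL}, on the disc $\Delta=O(\pi)$ the function $\pi^{-2}\Phi$ is integral, and its reduction has degree $4$ in $\Delta/\pi$. So $\tau$ has a zero in this disc. By (II) and \eqref{eq:small}, that zero has $r\ge4/3$, which we have excluded. This completes the proof of Proposition \ref{prop:ind}, and of Theorems \ref{thm:2adic} and \ref{thm:main}. \qed

\section{Real zeros and monodromy-free potentials}

By Crum's theorem \cite{Cr}, the function $e^{-x^2/2}W_{I\cup\{j\}}/W_I$ solves a Schr\"odinger equation with potential
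\begin{equation}\label{eq:V}
x^2-2(\log W_I)''+\mathrm{const}.
\end{equation}

\noindent\emph{Proof of Corollary \ref{cor:coprime}.} At a zero $x_0\neq0$ of $W_I$, the potential has principal part $2/(x-x_0)^2$, so every nonzero solution has order $-1$ or $2$. Hence $W_{I\cup\{j\}}$ has order $0$ or $3$ at $x_0$, and Theorem \ref{thm:main} excludes $3$. Next, the Wronskian of $W_{I\cup\{j\}}$ and $W_{I\cup\{k\}}$ equals $\pm W_IW_{I\cup\{j,k\}}$. So a common zero of these two is a zero of $W_I$ or of $W_{I\cup\{j,k\}}$, and by the first part it must be $0$. \qed

\medskip\noindent\emph{Proof of Corollary \ref{cor:sparse}.} Let $e_1<\dots<e_m$ be the orders of vanishing at $x_0$ that occur in the span of the $m$ polynomials. Their Wronskian has order $\sum_j(e_j-j+1)$ at $x_0$, which is at least $2$ if $e_m>m$. \qed

\medskip\noindent\emph{Proof of Corollary \ref{cor:real}.} Theorem 1.4 of \cite{GG} gives this count for Wronskians of eigenfunctions of an even potential, provided that the eigenfunctions are semi-degenerate. For Hermite functions, semi-degeneracy \cite[Definition 1.2]{GG} is the statement of Corollary \ref{cor:coprime} for real zeros. \qed

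\medskip\noindent\emph{Proof of Corollary \ref{cor:potential}.} By Oblomkov's theorem \cite{Ob}, every such potential has the form \eqref{eq:V}. Now apply Theorem \ref{thm:main}. \qed

\section{Examples}

\subsection{Hermite polynomials}
For $\lambda=(2,2)$ and $\omega=0$ we have $12\tau=1+3u^2$. Its zeros lie in $K$ and satisfy $u\equiv1\pmod2$, as in Lemma \ref{lem:base}. For $\lambda=(4)$ we have $24\tau=1+6u+3u^2$. Its zeros $u=-1\pm\sqrt6/3$ satisfy $v(u-i)=3/2$, and $t=f_*^2+w$ with $w$ odd in $K(\sqrt6)$ and $v(w)=-1/2$. This is Case 1 of the induction, in which $a=-1$ passes to $\bar a=-1/2$.

\subsection{Laguerre polynomials}
The Wronskian of $H_{2n_1},\dots,H_{2n_m}$ is a multiple of $x^{m(m-1)/2}$ times the Wronskian of $L^{(-1/2)}_{n_1},\dots,L^{(-1/2)}_{n_m}$ evaluated at $x^2$. Including the degree $0$ raises the parameter by one, since $(L_n^{(\alpha)})'=-L_{n-1}^{(\alpha+1)}$. Hence every Wronskian of Laguerre polynomials with $\alpha=-\frac12,\frac12,\frac32,\dots$ has only simple nonzero zeros.

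This fails for some other parameters; see \cite{BK}. For example, $L_1^{(5)}$ and $L_4^{(5)}$ both vanish at $x=6$, so their Wronskian has a triple zero there.

\end{document}
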